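\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Atheorem}{Theorem}
\renewcommand{\theAtheorem}{\Alph{Atheorem}}
\newtheorem{Acorollary}[Atheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Finitely presented simple quotients of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every non-elementary hyperbolic group maps onto an infinite finitely presented simple group. If it has no non-trivial finite normal subgroup, then it is a limit of such quotients in the space of marked groups, and hence a limit of isolated points.
\end{abstract}

\section*{Introduction}

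For a countable group $G$, let $\mathcal{N}(G)$ be the set of its normal subgroups, with the Chabauty topology inherited from $2^G$. If $G$ is free of rank $k$, this compact space is the space of marked groups on $k$ generators. If $G$ is abelian, its homeomorphism type was determined by Cornulier, Guyot and Pitsch \cite{CGP10}. Their analysis starts from the isolated points, which in the abelian case are dense whenever they exist. In the space of marked groups, it is already difficult to say which groups lie in the closure of the isolated points.

By \cite{CGP07}, a marked group is isolated if and only if it is finitely presented and some finite set of non-trivial elements meets every non-trivial normal subgroup. The basic examples are finite groups and finitely presented simple groups. The same paper asks whether every hyperbolic group is a limit of isolated groups. This is clear for residually finite groups, but the general method for constructing quotients of hyperbolic groups does not help. Small cancellation \cite{Gro87,Ols93} yields hyperbolic groups at each finite stage, and the infinite simple groups that it yields in the limit are not finitely presented. Our main result provides finitely presented ones.

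\begin{Atheorem}[Theorem \ref{main}]\label{thA}
Let $G$ be a non-elementary hyperbolic group with no non-trivial finite normal subgroup, and let $E\subset G$ be finite. Then there is a homomorphism from $G$ onto an infinite finitely presented simple group which is injective on $E$.
\end{Atheorem}

The hypothesis is necessary, since a finite normal subgroup dies in every infinite simple quotient. A hyperbolic group has a largest finite normal subgroup, and after dividing by it we see that \emph{every non-elementary hyperbolic group has an infinite finitely presented simple quotient}. To our knowledge, it was not known that such a group always has a finitely presented simple quotient, finite or infinite.

\begin{Acorollary}[see Paragraph \ref{concl}]\label{corB}
Every hyperbolic group with no non-trivial finite normal subgroup, and in particular every torsion-free hyperbolic group, is a limit of isolated groups in the space of marked groups. If it is non-elementary, it is a limit of infinite finitely presented simple groups.
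\end{Acorollary}

This answers the question of \cite{CGP07} for these groups; we do not settle it when there is a non-trivial finite normal subgroup. It also follows that Champetier's Cantor set \cite{Cha00}, the closure of the set of non-elementary torsion-free hyperbolic groups, lies in the closure of the isolated points.

\begin{Acorollary}[see Paragraph \ref{concl}]\label{corC}
Any finite family of non-elementary hyperbolic groups has a common infinite finitely presented simple quotient.
\end{Acorollary}

The quotients are relatives of Thompson's group $V$. Recall that a group $T$ of homeomorphisms of a Cantor set is \emph{full} if it contains every homeomorphism that agrees locally with elements of $T$.

\begin{Atheorem}[Theorem \ref{main}]\label{thD}
The quotient in Theorem \ref{thA} can be taken to be the derived subgroup of a finitely presented full group, acting minimally by rational homeomorphisms on an irreducible one-sided shift of finite type.
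\end{Atheorem}

Infinite finitely presented simple groups with Kazhdan's Property (T) are known among Kac-Moody groups \cite{CR09}. Theorem \ref{thD} gives examples of a different nature.

\begin{Acorollary}[see Paragraph \ref{kazh}]\label{corE}
There is a minimal full group of homeomorphisms of the Cantor set whose derived subgroup is finitely presented, is simple and has Property (T).
\end{Acorollary}

The closest earlier work is that of Belk, Bleak, Matucci and Zaremsky \cite{BBMZ}. Building on \cite{BBM21}, they proved that every hyperbolic group \emph{embeds} in a finitely presented simple group. This has since been announced for all finitely generated groups with solvable word problem \cite{OAI26}. An embedding of $G$ gives no non-trivial point of $\mathcal{N}(G)$, and surjectivity is the issue here. We use the finite presentability criterion of \cite{BBMZ}, and we do not use \cite{OAI26}. Our coding of the boundary adapts the coding by horofunctions of Gromov and Coornaert--Papadopoulos \cite{Gro87,CP93} to a fine graph in the sense of Bowditch \cite{Bow12}.

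The new ingredient is a way to deform the boundary action. Choose a malnormal quasiconvex free subgroup $H$ of $G$. Then $G$ acts on a Cantor set of infinite normal forms, in which elements of $H$ appear as syllables. A long syllable is a bottleneck: a generator of $G$ rewrites what precedes it, multiplies it by a short element of $H$, and leaves the rest alone. We show that the action of $H$ can be altered on the points whose first syllable is very long, with almost complete freedom, and that the altered action still extends to $G$. A suitable alteration makes the image of $G$ equal to the derived subgroup of a full group, while keeping the contraction property that gives a finite presentation.

\setcounter{tocdepth}{1}
\tableofcontents

Section \ref{full} collects what we need on full groups and does not involve $G$. Section \ref{space} constructs the Cantor set and proves that it is a shift of finite type. Section \ref{deform} deforms the action (Paragraph \ref{ext}) and proves the results stated above.

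\section{Preliminaries on full groups}\label{full}

\subsection{Similarities}

In this section, $Y$ is the Cantor set of right-infinite edge paths in a finite directed graph that is strongly connected and is not a cycle. The map $\sigma\colon Y\to Y$ deletes the first edge. A continuous map $\phi$ defined near $y$ is a \emph{similarity at $y$} if $\sigma^j\phi=\sigma^i$ near $y$ for some $i,j\ge0$. Equivalently, near $y$ it has the form $\alpha\xi\mapsto\beta\xi$ for two finite paths $\alpha,\beta$. Germs of similarities are stable under composition and inversion. Let $V$ be the full group of homeomorphisms of $Y$ that are similarities at every point.

Let $T$ be a full group. A \emph{$T$-map} is a homeomorphism $\phi\colon A\to A'$ between clopen subsets that agrees locally with elements of $T$. If $A\cap A'=\emptyset$, the \emph{swap} of $\phi$ is the element of $T$ equal to $\phi$ on $A$, to $\phi^{-1}$ on $A'$, and to the identity elsewhere. For $U$ clopen, $T_U$ is the subgroup of elements supported in $U$. A subset is \emph{proper} if it is not $Y$, and $t$ has \emph{proper support} if $t\in T_U$ for some proper clopen $U$.

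The $V$-maps are the homeomorphisms between clopen sets that are similarities at every point. By the hypothesis on the graph, every clopen set is sent into any given non-empty open set by some $V$-map. We use this fact without further mention.

\subsection{Derived subgroups}

Let $T$ be a full group containing $V$. The arguments in this paragraph are of a classical type; compare \cite{Mat15,Nek19}. We write $[s,t]=sts^{-1}t^{-1}$. If $t\in T_{U}$ and $W$ is a non-empty clopen set disjoint from $U$, choose a swap $v\in V_{U\cup W}$ that moves $U$ into $W$. Then
\begin{equation}\label{displ}
vtv^{-1}\in T_W,\quad\text{and $[t,v]$ agrees with $t$ outside $W$.}
\end{equation}

\begin{lemma}\label{extend}
Let $U$ be clopen. Every $T$-map $\phi\colon A\to A'$ with $A,A'\subsetneq U$ extends to an element of $[T_U,T_U]$.
\end{lemma}
\begin{proof}
Choose disjoint non-empty clopen sets $W\subset U\setminus A$ and $W'\subset U\setminus A'$. Factor $\phi$ into $T$-maps $A\to A_1\to A_2\to A'$ with $A_1\subsetneq W$ and $A_2\subsetneq W'$. Each factor extends to its swap, whose support is strictly contained in $U$. By \eqref{displ}, it also extends to a commutator in $T_U$.
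\end{proof}

\begin{lemma}\label{simple}
The group $N=[T,T]$ is generated by the subgroups $[T_U,T_U]$ with $U$ proper clopen, and it is simple.
\end{lemma}
\begin{proof}
These subgroups generate a normal subgroup $N_0$ of $T$. Any $t\neq1$ moves some small non-empty clopen set $A$ off itself. If $v$ is the swap of $t|_A$, then $v$ and $vt$ have proper support. So $T$ is generated by elements of proper support. Let $t_i\in T_{U_i}$ $(i=1,2)$ be two such elements. Choose disjoint non-empty clopen sets $W_i\subsetneq Y\setminus U_i$. By \eqref{displ}, $t_i$ is congruent modulo $N_0$ to an element of $T_{W_i}$. Hence $T/N_0$ is abelian and $N_0=N$.

Let $M$ be normal in $N$ and let $1\ne g\in M$. Choose non-empty clopen sets $U_0\subsetneq U$ with $gU\cap U=\emptyset$, and let $t_1,t_2\in T_{U_0}$. Apply \eqref{displ} with two disjoint subsets of $U\setminus U_0$. We get $r_1,r_2\in N\cap T_U$ with $[r_1,r_2]=[t_1,t_2]$. This element equals $[[r_1,g],r_2]$, so $M$ contains $[T_{U_0},T_{U_0}]$. By Lemma \ref{extend}, $N$ moves any proper clopen set into $U_0$. Thus $M=N$.
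\end{proof}

\begin{lemma}\label{frag}
If $U,U'$ are clopen, cover $Y$ and intersect, then $[V_U,V_U]$ and $[V_{U'},V_{U'}]$ generate $[V,V]$.
\end{lemma}
\begin{proof}
Let $A$ be proper clopen; by symmetry assume $U'\not\subset A$. By Lemma \ref{extend}, some element of $[V_{U'},V_{U'}]$ moves $A\cap U'$ into $U\cap U'$. It moves $A$ into $U$, so it conjugates $[V_A,V_A]$ into $[V_U,V_U]$. Now apply Lemma \ref{simple}.
\end{proof}

We also use the following known fact. Simplicity and finite generation are due to Matui \cite[\S4, \S6]{Mat15}. The bound on the number of generators is the theorem of Bleak, Elliott and Hyde \cite{BEH24} on finitely generated simple vigorous groups; the group is vigorous by Lemma \ref{extend}.

\begin{theorem}\label{twogen}
For $U$ non-empty and clopen, $[V_U,V_U]$ is an infinite simple group generated by two elements.
\end{theorem}

\begin{proposition}\label{contains}
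Let $\Pi$ be a group of homeomorphisms of $Y$ containing $[V,V]$. Assume that $\Pi$ is generated by elements each of which is a similarity on some non-empty open set. Let $T$ be the group of homeomorphisms that agree locally with elements of $\Pi$. Then $V\le T$ and $[T,T]\le\Pi$.
\end{proposition}
\begin{proof}
Lemma \ref{extend}, applied to $V$, shows that $V\le T$. It also shows that each given generator agrees on a small open set with an element of $[V,V]$. So $\Pi$ is generated by $[V,V]$ and elements of proper support.

Let $T'$ be the set of $t\in T$ that agree, on each proper clopen set, with some element of $\Pi$. This is a subgroup containing $\Pi$ and $V$. We claim that $T'=T$.

Fix $V$-maps $\iota_1,\iota_2,\iota_3$, defined on $Y$, with disjoint images. For a $T$-map $\phi$ and $i\neq j$, let $\tau_{ij}(\phi)$ be the swap of $\iota_i\phi\iota_j^{-1}$. Let $\mathcal{M}$ be the set of $\phi$ such that $\tau_{ij}(\phi)\in T'$ for all $i\ne j$. It contains the $V$-maps and is stable under finite disjoint unions. It is stable under composition of $\phi\colon A\to A'$ and $\phi'\colon A'\to A''$, because
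$$\tau_{ik}(\phi'\phi)=\tau_{ij}(\phi')\,\tau_{jk}(\phi)\,\tau_{ij}(\phi')\qquad(i,j,k\text{ distinct}).$$
Let $g\in\Pi$ have proper support, and let $g_i$ be $\iota_ig\iota_i^{-1}$ extended by the identity. By Lemma \ref{extend}, $g_i$ is conjugate to $g$ under $[V,V]$. Since $\tau_{ij}(g|_A)=g_i\tau_{ij}(\id_A)g_i^{-1}$, we get $g|_A\in\mathcal{M}$ for every clopen $A$. Therefore $\mathcal{M}$ contains all $T$-maps.

For $t\in T$, the element $\tau_{12}(t)\tau_{12}(\id_Y)$ of $T'$ acts on $\iota_1Y$ as $\iota_1t\iota_1^{-1}$. If $A$ is proper clopen, then $\iota_1|_A$ and $\iota_1|_{tA}$ extend to elements of $V$. So $t$ agrees on $A$ with an element of $T'$, hence with an element of $\Pi$. This proves the claim.

Now let $t_1,t_2\in T_U$ with $U$ proper. Choose disjoint non-empty clopen sets $W_1,W_2$ outside $U$, and $r_i\in\Pi$ agreeing with $t_i$ outside $W_i$. Then $[t_1,t_2]=[r_1,r_2]\in\Pi$. We conclude by Lemma \ref{simple}.
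\end{proof}

\subsection{Finite presentability}

Let $t$ be a homeomorphism of $Y$ and $\alpha$ a finite path. Let $\beta$ be the longest common prefix of the paths $t(\alpha\xi)$. The \emph{local action} $t|_\alpha$ is defined by $t(\alpha\xi)=\beta\, t|_\alpha(\xi)$. One calls $t$ \emph{rational} if it has finitely many local actions. Its \emph{nucleus} is the set of local actions that occur for infinitely many $\alpha$. The following is the theorem that full contracting rational similarity groups are finitely presented, stated for our $Y$.

\begin{theorem}[Belk, Bleak, Matucci, Zaremsky {\cite{BBMZ}}]\label{bbmz}
Let $T$ be a full group of rational homeomorphisms of $Y$ containing $V$. If the union of the nuclei of its elements is finite, then $T$ is finitely presented.
\end{theorem}

\begin{lemma}\label{crit}
Let $T$ be a full group containing $V$, and let $\Phi\subset T$ be finite. Assume that for all $t\in T$ and $y\in Y$ there are $i\ge1$, $j\ge0$ and $\varphi\in\Phi$ such that $\sigma^jt=\varphi\sigma^i$ near $y$. Then $T$ consists of rational homeomorphisms and is finitely presented.
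\end{lemma}
\begin{proof}
Fix $t$. By compactness, for every long enough $\alpha$, one such identity with $i$ less than the length of $\alpha$ holds on all paths $\alpha\xi$, and the first $j+1$ edges of $t(\alpha\xi)$ do not depend on $\xi$. Then $t|_\alpha=\varphi|_{\alpha'}$, where $\alpha'$ is $\alpha$ without its first $i$ edges. Taking $t\in\Phi$ and inducting on the length of $\alpha$, we see that the elements of $\Phi$ have finitely many local actions in all. It follows that every $t\in T$ is rational, with nucleus contained in this finite set. So Theorem \ref{bbmz} applies.
\end{proof}

\begin{proposition}\label{derivedfp}
Let $T$ be a finitely presented full group containing $V$. If $N=[T,T]$ is finitely generated, then it is finitely presented.
\end{proposition}
\begin{proof}
Fix a $V$-map $\iota$ from $Y$ onto a proper subset, and put $U=Y\setminus\iota Y$. Let $\psi(t)$ be $\iota t\iota^{-1}$ extended by the identity, so that $\psi$ is an isomorphism $T\to T_{\iota Y}$.

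Step 1: a simply connected complex. The vertices of $\Delta$ are the $T$-maps from $U$ onto proper subsets of $Y$. Finitely many vertices span a simplex if their images are pairwise disjoint and do not cover $Y$. Fix an atomless probability measure of full support on $Y$. Every non-empty open set contains images of vertices of arbitrarily small measure.

Any two vertices have neighbours that are adjacent to each other, so $\Delta$ is connected. Consider a loop $\phi_1,\dots,\phi_n$. Call a vertex small if the measure of its image is less than $1/(2n)$ and less than half the measure of each $Y\setminus\phi_iU$. Choose a small vertex $\chi_i$ spanning a triangle with $\phi_i$ and $\phi_{i+1}$, and push the loop across these triangles. The images of $\chi_{i-1},\phi_i,\chi_i$ do not cover $Y$. So some small vertex $\phi'_i$ spans a triangle with $\chi_{i-1},\phi_i$ and one with $\phi_i,\chi_i$, and we can replace $\phi_i$ by $\phi'_i$. The images of the $2n$ vertices of the new loop do not cover $Y$, so this loop lies in the link of a vertex. Thus $\Delta$ is simply connected.

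Step 2: a relative presentation. By Lemma \ref{extend}, $N$ is transitive on ordered $k$-simplices. The simplex $(\id_U,\iota|_U,\dots,\iota^k|_U)$ has pointwise stabilizer $N\cap\psi^{k+1}(T)$. This group lies between $\psi^{k+1}(N)$ and $\psi^{k+1}(T)$, so it is finitely generated. By Brown's presentation theorem \cite{Bro84}, $N$ is obtained from the vertex stabilizer $M=N\cap\psi(T)$ by adding finitely many generators and relations.

Step 3: the inclusion $M\to N$ factors through a finitely presented group. Put $M'=\psi^{-1}(N)$. The quotient $T/M'$ is finitely generated abelian. Choose a finite index subgroup $T_1\supset M'$ of $T$ with $T_1/M'$ free abelian, and $t_1,\dots,t_r\in T_1$ lifting a basis. Choose conjugates $u_i$ of $\psi(t_i)$ supported in pairwise disjoint clopen subsets of $U$. The $u_i$ commute with each other and with $\psi(T)$. Hence
$$t\mapsto\psi(t)\,u_1^{-k_1}\cdots u_r^{-k_r},\qquad\text{where }t\in t_1^{k_1}\cdots t_r^{k_r}M',$$
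is a homomorphism $T_1\to N$. It restricts to the isomorphism $\psi\colon M'\to M$, and $T_1$ is finitely presented.

Step 4: conclusion. Write $N$ as a direct limit of finitely presented groups $N_k$. By Step 3, the inclusion $M\to N$ lifts to some $N_k$. We may assume that the extra generators of Step 2 lift too and, after increasing $k$, that the extra relations hold. So $N$ is a retract of $N_k$, and is finitely presented.
\end{proof}

\section{A space of normal forms}\label{space}

From now until Paragraph \ref{concl}, $G$ is a hyperbolic group and $H\ne G$ is a malnormal quasiconvex subgroup, free on $h_1,h_2,h_3$. Put $B=\{h_1^{\pm1},h_2^{\pm1},h_3^{\pm1}\}$, and write $\ell(u)$ for the reduced length of $u\in H$. Each left coset of $H$ is a tree, with edges $(x,xh)$ for $h\in B$; its metric is denoted $d_H$.

\subsection{The graph of cosets}

Choose a finite set $S\subset G\setminus H$ such that $\A=B\sqcup S$ generates $G$, the double cosets $HsH$ $(s\in S)$ are distinct, and $HSH$ is stable under inversion. Write $|g|$ for the word length with respect to $\A^{\pm1}$. Let $X$ be the graph with vertex set $G/H$ in which $xH$ and $x'H$ are adjacent if $x^{-1}x'\in HSH$, and let $d$ be its metric. By malnormality, each oriented edge is $(xH,xsH)$ for a unique pair $(x,s)\in G\times S$. We call $x$ its \emph{foot}.

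The group $G$ is hyperbolic relative to $H$. So $X$ is hyperbolic and \emph{fine}, meaning that each edge lies on finitely many circuits of any given length \cite[\S4 and Theorem 7.11]{Bow12}. Fix an integer $\delta\ge1$ with the following two properties. Each vertex on a side of a geodesic triangle is within $\delta$ of a vertex on the other two sides. On geodesics $[v,w]$ and $[v',w]$, the vertices at distance $r$ from $w$ are within $\delta$ of each other whenever $r\le d(v,w)-d(v,v')$.

By fineness, there is a finite symmetric set $F\subset G$, containing $1$, such that $x^{-1}x'\in F$ whenever $x,x'$ are feet of oriented edges on a common circuit of length at most $8\delta+4$. Let $C_0$ be the maximum of $\ell$ on $F\cap H$. The next lemma is a standard estimate on angles in fine graphs.

\begin{lemma}\label{angles}
\begin{itemize}
\item[(i)] Suppose that some geodesic $[v,v']$ avoids the vertex $m$. Then the feet of the first edges of any geodesics $[m,v]$ and $[m,v']$ are at $d_H$-distance at most $C_0$.
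\item[(ii)] Let $e,e'$ be edges of geodesics $[v,w]$, $[v',w]$, oriented towards $w$ and starting at the same distance $r$ from $w$. If $r\le d(v,w)-d(v,v')-\delta$, their feet satisfy $x^{-1}x'\in F$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $q\in[m,v]$ be at distance $\delta+1$ from $m$, or $q=v$ if $d(m,v)\le\delta+1$. A path of length at most $\delta$ avoiding $m$ joins $q$ to a vertex $q_1$ of $[m,v']\cup[v,v']$. Define $q',q_1'$ symmetrically. If $q_1\in[m,v']$ or $q'_1\in[m,v]$, we have passed from one geodesic to the other. Otherwise $q_1,q'_1$ lie on $[v,v']$, within $2\delta+1$ of $m$, and we join them along $[v,v']$. In all cases, the neighbours of $m$ on the two geodesics are joined by a path of length at most $8\delta+2$ avoiding $m$. So the two edges are equal or lie on a circuit of length at most $8\delta+4$.

(ii) Join the two geodesics by paths of length at most $\delta$, at distances $r+\delta$ and $\max(r-1-\delta,0)$ from $w$. The origins of $e,e'$ are then connected through vertices at distance $\ge r$ from $w$, and their endpoints through vertices at distance $\le r-1$. So $e=e'$, or they lie on a circuit of length at most $6\delta+2$.
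\end{proof}

\subsection{Configurations}

Fix a left-invariant total order on the free group $H$; it orders every left coset. Fix a total order on $S$. The oriented edges $(x,s)$ leaving a vertex are then ordered lexicographically, in a $G$-invariant way.

A \emph{configuration} $y$ consists of a map $a_y\colon G\to\A$, whose values we call \emph{pointers}, and a $1$-Lipschitz \emph{height} function $f_y\colon G/H\to\Z$, defined up to an additive constant. We write $f_y(x)$ for $f_y(xH)$. An oriented edge is \emph{descending} if it lowers the height. Under pointwise convergence, configurations form a compact metrizable space, on which $G$ acts by left translation.

A \emph{target} is a pair $(w,\eta)$, where $w$ is a vertex of $X$ and $\eta$ is an end of the tree $w$. It defines a configuration as follows. The height is $d(\cdot,w)$. A vertex $v\neq w$ has finitely many descending edges, by Lemma \ref{angles}(i) with the two endpoints equal to $w$. If $(x,s)$ is the least one, we call $x$ the \emph{exit} of $v$ and set $a_y(x)=s$. The exit of $w$ is $\eta$. At every other $x\in G$, the pointer is the letter $h\in B$ such that $xh$ is one step closer to the exit of $xH$.

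Let $Y$ be the closure of the set of configurations defined by targets. It is $G$-invariant. Every $y\in Y$ has the following properties.
\begin{itemize}
\item[(Y1)] In each coset, the pointers lead along the tree to a single point or end, called its exit. If the exit is a point $x$, then $(x,a_y(x))$ is a descending edge.
\item[(Y2)] If a coset has a descending edge, then it has finitely many, its exit is a point $x$, and $(x,a_y(x))$ is the least of them.
\end{itemize}
Indeed (Y1) is a closed condition. Property (Y2) passes to limits because, for targets, the descending edges at a vertex have feet within $C_0$ of each other.

The \emph{ray} of $y$ from $x$ is the sequence $x_0=x$, $x_{i+1}=x_ia_y(x_i)$. It projects to a geodesic of $X$. The \emph{word} of $y$ is the sequence of pointers along the ray from $1$. It has the form $u_0s_1u_1s_2\cdots$, where $s_i\in S$ and the \emph{syllables} $u_i$ are reduced words in $B$. A syllable may be empty, and there may be a last syllable, which is then infinite. Put
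$$\epsilon(y)=u_0,\qquad\mu(y)=\sup_i\ell(u_i),\qquad Z_n=\{y\in Y\mid\ell(\epsilon(y))\ge n\}.$$
Thus $\epsilon(y)$ is the exit of $H$, and $Z_n$ is clopen. For $u\in H$, the word of $uy$ is obtained by replacing $u_0$ with the reduced form of $uu_0$. Finally, put $\sigma(y)=a_y(1)^{-1}y$. This map deletes the first letter of the word.

\subsection{Bottlenecks}

Outside $H$, all targets $(H,\eta)$ have the same pointers, which we denote by $\omega(x)$. Following them from $x\in G$, we first reach $H$ at a point $\pi(x)$; in particular $\pi(x)=x$ for $x\in H$. We have $\pi(ux)=u\pi(x)$ for $u\in H$, and $\pi$ is constant on each coset $xH\neq H$.

\begin{lemma}\label{bottle}
There is an integer $C\ge1$ such that:
\begin{itemize}
\item[(i)] $d_H(\pi(x),\pi(xg))\le C|g|$ for all $x,g\in G$;
\item[(ii)] if $y\in Y$, $x\notin H$ and $d_H(\pi(x),\epsilon(y))>C$, then $a_y(x)=\omega(x)$ and $f_y(x)-f_y(1)=d(xH,H)$.
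\end{itemize}
\end{lemma}
\begin{proof}
For $x\notin H$, some geodesic $[H,xH]$ starts with the edge $\pi(x)\cdot(H,s^{-1}H)$ for some $s\in S$. The foot of this edge is at bounded distance from $\pi(x)$.

For (i), we may assume $g\in\A^{\pm1}$. The case $g\in B$ is clear. If $x\in H$, then $\pi(xg)=x\pi(g)$, and the case $xg\in H$ is symmetric. Otherwise the edge from $xH$ to $xgH$ avoids $H$, and Lemma \ref{angles}(i) applies.

In (ii), the hypothesis and the conclusion are clopen conditions on $y$. So we may assume that $y$ comes from a target $(w,\eta)$. For $C$ large enough, Lemma \ref{angles}(i) shows that every geodesic from $xH$ to $w$ passes through $H$. Hence $d(xH,w)=d(xH,H)+d(H,w)$, and the same edges at $xH$ descend towards $w$ and towards $H$.
\end{proof}

Put $n_0=C+1$ and $P=\{p\in G\mid\pi(p^{-1})=1\}$. Each $g\in G$ can be written uniquely as $pc$ with $p\in P$ and $c\in H$, and then $c=\pi(g^{-1})^{-1}$. For $p\in P$, let $[p]$ be the word read along the pointers $\omega$ from $p^{-1}$ to $1$. It represents $p$, and it is empty or ends with a letter of $S$. Let $\mu(p)$ be the largest length of its syllables. Note that
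\begin{equation}\label{suffix}
\text{if $1\neq p\in P$, then $Hp\subset P$, and $a^{-1}p\in P$ for $a$ the first letter of $[p]$.}
\end{equation}

\begin{lemma}\label{words}
\begin{itemize}
\item[(i)] If $p\in P$ and $z\in Z_{n_0}$, the word of $pz$ is $[p]$ followed by the word of $z$.
\item[(ii)] If a prefix of the word of $y\in Y$ is empty or ends with a letter of $S$, then it is $[p]$ for some $p\in P$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The word of $pz$ is read along the ray of $z$ from $p^{-1}$. By Lemma \ref{bottle}(ii), this ray follows $\omega$ until it reaches $1$.

(ii) We may assume that $y$ comes from a target. After a translation, we must show that a ray for a target $(w,\eta)$ which reaches $H$ follows $\omega$ until then. At each earlier vertex, the edges descending towards $H$ are among those descending towards $w$, and they include the least of the latter. So the two least edges agree.
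\end{proof}

For $n\ge n_0$, the decompositions $y=pz$ with $p\in P$ and $z\in Z_n$ therefore correspond exactly to the syllables of $y$ of length at least $n$. The word $[p]$ is the prefix that precedes the syllable.

\begin{lemma}\label{key}
Let $g\in G$ and $p\in P$, and write $gp=p'c$ with $p'\in P$, $c\in H$. Let $n\ge n_0$.
\begin{itemize}
\item[(i)] We have $\ell(c)\le C|g|$.
\item[(ii)] If $\mu(p)\ge n_0+C|g|$, then $c=1$.
\item[(iii)] If $\mu(p)<n$, then $\mu(p')<n+C|g|$. Likewise, if $y\in Y$ and $\mu(y)<n$, then $\mu(gy)<n+C|g|$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{bottle}(i), applied to $p^{-1}$ and $p^{-1}g^{-1}$.

Suppose that $y$ has a syllable $u$ of length at least $n+C|g|$. Let $y=p_1z_1$ be the corresponding decomposition, and write $gp_1=p'_1c_1$. Then $gy=p'_1(c_1z_1)$ and $c_1z_1\in Z_n$. So the word of $gy$ is obtained from that of $y$ by replacing the prefix $[p_1]u$ with $[p'_1]u'$, where $u'$ is the reduced form of $c_1u$. In particular $\mu(gy)\ge n$.

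If $\mu(p)\ge n+C|g|$, apply this to $y=pz$, with $z\in Z_{n_0}$ and $u$ a syllable of $[p]$. The prefix $[p]$ becomes a prefix of the word of $gy$ that represents $gp$, contains $u'$ and ends with a letter of $S$. By Lemma \ref{words}(ii), $gp\in P$ and $\mu(gp)\ge n$. This gives (ii).

Part (iii) follows by applying these two conclusions to $g^{-1}$ and to $gy$ or $p'$. In the second case $g^{-1}p'\in P\cap pH$, so $g^{-1}p'=p$.
\end{proof}

\subsection{Contraction and finite type}

\begin{lemma}\label{contr}
Let $y\in Y$ and $g\in G$. Let $(x_i)$ and $(x'_j)$ be the rays of $y$ from $1$ and from $g^{-1}$. Then $(x'_j)^{-1}x_i\in F$ for pairs $(i,j)$ with both $i$ and $j$ arbitrarily large. If $\mu(y)=\infty$, the two rays merge.
\end{lemma}
\begin{proof}
If $\mu(y)=\infty$, write $y=pz$ with $z\in Z_{n_0+C|g|}$. By Lemma \ref{bottle}, both rays enter the coset $pH$, where they merge by (Y1).

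Otherwise $\mu(gy)<\infty$ as well, so both rays make infinitely many descending steps. For every low enough height, each of them makes exactly one step down from that height, at $x_i$ and $x'_j$ say. Choose a target whose configuration agrees with $y$ along both rays, up to and including these steps. Then Lemma \ref{angles}(ii) applies.
\end{proof}

The \emph{type} of $y$ consists of $a_y(1)$ and the integers $f_y(x)-f_y(1)$ for $x\in F$. There are finitely many types, and the type is locally constant.

\begin{proposition}\label{sft}
A point $y\in Y$ is determined by the types of the points $\sigma^iy$, $i\ge0$. The system $(Y,\sigma)$ is topologically conjugate to a shift as in Section \ref{full}.
\end{proposition}
\begin{proof}
These types determine the ray $(x_i)$ from $1$ and the heights on all the sets $x_iF$. For $g\in G$ we have
$$f_y(g)=\min\{\,d(gH,x_ixH)+f_y(x_ix)\mid i\ge0,\ x\in F\,\}.$$
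Indeed $f_y$ is $1$-Lipschitz, and the ray from $g$ is a descending geodesic that meets some $x_iF$ by Lemma \ref{contr}. So $f_y$ is determined. By (Y2), so are the pointers in every coset with a descending edge. In any other coset the rays never leave, by (Y1). Then $\mu(y)=\infty$ by Lemma \ref{key}(iii), so these rays merge with $(x_i)$. This determines the exit, and hence the pointers.

Thus $(Y,\sigma)$ is a one-sided subshift. The map $\sigma$ is open, because on each clopen set $\{a_y(1)=a\}$ it is the restriction of the homeomorphism $a^{-1}$. A one-sided subshift with open shift map is of finite type \cite{Par66}. So $Y$ is the space of infinite edge paths in a finite directed graph, in which we may assume that every edge starts such a path.

Identify an end $\eta$ of $H$ with the configuration of the target $(H,\eta)$. By Lemma \ref{bottle}(ii),
\begin{equation}\label{nbhd}
\text{the sets $\{z\mid\epsilon(z)\text{ begins with }u\}$, for $u$ a prefix of $\eta$, form a neighbourhood basis of $\eta$.}
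\end{equation}
Let $U\subset Y$ be non-empty and open, and let $y\in Y$. The set $U$ contains a point $p\eta$ with $p\in P$. Choose $u\in H$ that begins with a long prefix of $\eta$ and such that $u\epsilon(y)$ is reduced as written. Then $puy\in U$, and a power of $\sigma$ sends $puy$ to $y$. So the graph is strongly connected. It is not a cycle, since $Y$ is infinite.
\end{proof}

The notions of Section \ref{full} now apply to $Y$. For $h\in B$, we have either $\sigma(hy)=y$ or $hy=\sigma(y)$ on a neighbourhood of each point. So $H$ acts by elements of $V$. By Lemma \ref{words}(i), each $p\in P$ restricts to a $V$-map on $Z_{n_0}$.

\begin{lemma}\label{shrink}
Suppose that $|x|\le L$ for all $x\in F$. Let $p\in P$ and $z,z'\in Z_{n_0+CL}$. Then $\sigma^i(pz)$ and $\sigma^i(pz')$ have the same type whenever $i$ is less than the length of $[p]$.
\end{lemma}
\begin{proof}
We have $\sigma^i(pz)=x_i^{-1}z$, where $x_i\notin H$ is obtained from $p^{-1}$ by following $i$ pointers $\omega$. Since $\pi(x_i)=1$, we have $\ell(\pi(x_ix))\le CL$ for $x\in F$. By Lemma \ref{bottle}(ii), the pointer at $x_i$ and the differences of heights on $x_iF$ do not depend on $z$.
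\end{proof}

\section{Deforming the action}\label{deform}

\subsection{The extension theorem}\label{ext}

Fix $L\ge2$ such that $|x|\le L$ for all $x\in F$, and such that $G$ is presented on $\A^{\pm1}$ by its relations of length at most $L$. Put
$$n_1=n_0+C(L+1),\qquad n_2=n_1+C(L+1),\qquad Y'=\{y\mid\mu(y)<n_0+C\}.$$

\begin{theorem}\label{extension}
Let $\theta\colon H\to V$ be a homomorphism such that $\theta(h)y=hy$ for all $h\in B$ and $y\notin Z_{n_2}$. Then $\theta$ extends to an action $\rho$ of $G$ on $Y$ by homeomorphisms, with the following properties.
\begin{itemize}
\item[(i)] If $|g|\le L$ and $\mu(y)<n_1$, then $\rho(g)y=gy$.
\item[(ii)] If $1\le|g|\le L$, then $\rho(g)\neq1$.
\item[(iii)] For $a\in\A^{\pm1}$, the map $\rho(a)$ is a similarity at every point outside $Y'$.
\item[(iv)] If $y\in Y'$ has first letter $a$, then $\rho(a^{-1})=\sigma$ near $y$.
\end{itemize}
\end{theorem}

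\begin{proof}
For $h\in B$, the bijections $\theta(h)$ and $h$ agree outside $Z_{n_2}$, so $\theta(h)Z_{n_2}=hZ_{n_2}$. By induction on $\ell(c)$ we get, for $c\in H$,
\begin{gather}
\theta(c)z=cz\quad\text{if }\ell(\epsilon(z))+\ell(c)\le n_2,\label{th1}\\
\theta(c)Z_n\subset Z_{n-\ell(c)}\quad\text{if }n\le n_2.\label{th2}
\end{gather}

Step 1: definition on generators. A \emph{chart} of $y$ is a decomposition $y=pz$ with $p\in P$, $\mu(p)<n_2-C$ and $z\in Z_{n_0+C}$. Points of $Y'$ have no chart. Every other point has one, given by its first syllable of length at least $n_0+C$.

Let $a\in\A^{\pm1}$. For $y\in Y'$, put $\rho(a)y=ay$. If $y=pz$ is a chart, put
\begin{equation}\label{def}
\rho(a)y=p'\,\theta(c)z,\qquad\text{where }ap=p'c,\ p'\in P,\ c\in H.
\end{equation}
The right-hand side equals $ay$ in two cases:
\begin{itemize}
\item if $\ell(\epsilon(z))<n_2-C$, by \eqref{th1} and Lemma \ref{key}(i);
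\item if $\mu(p)\ge n_0+C$, by Lemma \ref{key}(ii).
\end{itemize}
If $y$ has two different charts, the one at the earlier syllable is in the first case and the other is in the second. So $\rho(a)$ is well defined. Moreover,
\begin{equation}\label{same}
\rho(a)y=ay\quad\text{if }\mu(y)<n_2-C.
\end{equation}

Step 2: the relations. Let $a_1,\dots,a_k\in\A^{\pm1}$ with $k\le L$, and put $g_i=a_i\cdots a_1$.

If $\mu(y)<n_1$, then $\mu(g_iy)<n_1+CL=n_2-C$ for all $i$, by Lemma \ref{key}(iii). So \eqref{same} gives $\rho(a_k)\cdots\rho(a_1)y=g_ky$.

Otherwise, the first syllable of length at least $n_1$ gives $y=pz$ with $\mu(p)<n_1$ and $z\in Z_{n_1}$. Write $g_ip=p_ic_i$. Lemma \ref{key} gives $\mu(p_i)<n_2-C$ and $\ell(c_i)\le CL$. By \eqref{th2}, $\theta(c_i)z\in Z_{n_1-CL}=Z_{n_0+C}$. So $p_i$ and $\theta(c_i)z$ form a chart, for every $i$. Since $a_{i+1}p_i=p_{i+1}c_{i+1}c_i^{-1}$, induction gives
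\begin{equation}\label{iter}
\rho(a_k)\cdots\rho(a_1)y=p_k\,\theta(c_k)z.
\end{equation}

In both cases the result is $y$ when $g_k=1$. This includes the relations $aa^{-1}=1$. Hence $\rho$ defines an action of $G$ by bijections, and (i) holds.

Step 3: continuity. On the clopen set $pZ_{n_0+C}$ of points with a chart at a given $p$, the map $\rho(a)=p'\theta(c)p^{-1}$ is a composition of three $V$-maps. This proves (iii), and continuity outside $Y'$.

Let $y_k\to y\in Y'$. As $ay_k\to ay=\rho(a)y$, we may assume that $\rho(a)y_k\neq ay_k$ for all $k$. By Step 1, $y_k$ then has a chart $p_kz_k$ with $z_k\in Z_{n_2-C}$. The word of $y$ has no syllable that long, so the length of $[p_k]$ tends to infinity. Write $ap_k=p'_kc_k$. Since $\ell(c_k)\le C$, the elements $p'_k$ leave every finite subset of $G$, so the length of $[p'_k]$ tends to infinity too. Now
$$ay_k=p'_k\,(c_kz_k),\qquad\rho(a)y_k=p'_k\,(\theta(c_k)z_k),$$
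and both $c_kz_k$ and $\theta(c_k)z_k$ lie in $Z_{n_2-2C}\subset Z_{n_0+CL}$. By Lemma \ref{shrink} and Proposition \ref{sft}, the two sequences have the same limit. So $\rho(a)$ is continuous, and $\rho$ acts by homeomorphisms.

Step 4: the remaining assertions. Let $h\in B$. If $y\in Z_{n_0+C}$, the chart with $p=1$ gives $\rho(h)y=\theta(h)y$. Otherwise any chart has $p\ne1$, so $c=1$ by \eqref{suffix}, and $\rho(h)y=hy=\theta(h)y$. Thus $\rho$ extends $\theta$.

This gives (iv) when $a\in B$, because $y\notin Z_{n_2}$. When $a\in S$, consider any point with first letter $a$. In each of its charts, $[p]$ begins with $a$, so $a^{-1}p\in P$ by \eqref{suffix}. Hence $\rho(a^{-1})$ agrees with $a^{-1}$, that is with $\sigma$, at this point.

For (ii), choose $z$ with $\ell(\epsilon(z))=n_1$, and write $g=p'c$. By \eqref{iter} with $p=1$, and by \eqref{th1}, we have $\rho(g)z=p'(cz)$. If $p'=1$, then $c\ne1$ and the first syllable has changed. If $p'\neq1$, the first syllable of $p'(cz)$ has length at most $\mu(p')$, which is less than $n_0+CL<n_1$ by Lemma \ref{key}(iii). In both cases $\rho(g)z\ne z$.
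\end{proof}

\subsection{Contraction of the deformed action}

\begin{proposition}\label{contr2}
Let $\rho$ be as in Theorem \ref{extension}. For all $g\in G$ and $y\in Y$, there are $i\ge1$, $j\ge0$ and $x\in F$ such that $\sigma^j\rho(g)=\rho(x)\sigma^i$ near $y$.
\end{proposition}
\begin{proof}
Call the germ of $\rho(g)$ at $y$ \emph{basic} if both $y$ and $gy$ lie in $Y'$. Consider such a germ, and let $(x_i)$, $(x'_j)$ be the rays of $y$ from $1$ and from $g^{-1}$. Then $(gx'_j)$ is the ray of $gy$ from $1$. Since $\sigma Y'\subset Y'$, Theorem \ref{extension}(iv) gives
\begin{equation}\label{shifts}
\rho(x_i^{-1})=\sigma^i\ \text{ near }y,\qquad\rho((gx'_j)^{-1})=\sigma^j\ \text{ near }gy.
\end{equation}
By Lemma \ref{contr}, there are arbitrarily large $i$ and $j$ with $x=(x'_j)^{-1}x_i\in F$. We have $(gx'_j)^{-1}g=xx_i^{-1}$. Theorem \ref{extension}(i) therefore gives
$$\rho((gx'_j)^{-1})\rho(g)y=\rho(x)\sigma^iy=x\sigma^iy=\sigma^j(gy)=\rho((gx'_j)^{-1})(gy).$$
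So $\rho(g)y=gy$. By \eqref{shifts}, it follows that $\sigma^j\rho(g)=\rho(x)\sigma^i$ near $y$. Thus a basic germ satisfies the conclusion with $i$ and $j$ as large as we like.

The equality $\rho(g)y=gy$ shows that a product of composable basic germs is basic. Also, a germ of similarity $\nu$ from $y_1\in Y'$ to $y_2\in Y'$ is basic. Indeed, suppose $\sigma^j\nu=\sigma^i$. Let $g_1,g_2$ be represented by the prefixes of lengths $i,j$ of the words of $y_1,y_2$. Then $g_2g_1^{-1}y_1=y_2$, and $\nu$ is the germ of $\rho(g_2g_1^{-1})$ by Theorem \ref{extension}(iv).

Consider now the germ of a generator $\rho(a)$ at any point $y$. If $y\notin Y'$, it is a similarity. If $y\in Y'$ and $\rho(a)y=ay\notin Y'$, its inverse is a similarity, and so it is one too. Otherwise it is basic.

Hence every germ of an element of $\rho(G)$ is a product of similarities and basic germs. The similarities lying between two basic factors can be absorbed. So the germ is either a similarity, in which case we take $x=1$, or of the form $\nu'\gamma\nu$ with $\gamma$ basic and $\nu,\nu'$ similarities. In the latter case, write $\sigma^{l}\nu=\sigma^{k}$ and $\sigma^{l'}\nu'=\sigma^{k'}$, and choose an identity $\sigma^j\gamma=\rho(x)\sigma^i$ with $i>l$ and $j\ge k'$. Then $\sigma^{j-k'+l'}\nu'\gamma\nu=\rho(x)\sigma^{i-l+k}$.
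\end{proof}

\subsection{Choice of the deformation}

\begin{lemma}\label{theta}
There is a homomorphism $\theta\colon H\to V$, as in Theorem \ref{extension}, whose image contains $[V,V]$.
\end{lemma}
\begin{proof}
Let $R=Y\setminus Z_1$. The complement of $Z_{n_2+1}$ is the disjoint union of the sets $uR$ with $u\in H$, $\ell(u)\le n_2$. Choose a finite quotient $Q$ of $H$ into which these elements $u$ inject. Let $\eta^\pm\in Y$ be the ends $h_3^{\pm\infty}$.

Choose $V$-maps $\iota_q$ $(q\in Q)$, defined on $R$, with pairwise disjoint images, as follows. If $q$ is the image of some $u$ with $\ell(u)\le n_2$, take $\iota_q=u|_R$. Place the remaining images in $Z_{n_2+1}\setminus\{\eta^+,\eta^-\}$. The complement $U$ of all the images is a clopen neighbourhood of $\eta^+$ and $\eta^-$. Let $Q$ act by $q'\cdot\iota_q(r)=\iota_{q'q}(r)$, and trivially on $U$. This action is by elements of $V$.

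By Theorem \ref{twogen}, the group $[V_U,V_U]$ has two generators $\lambda_1,\lambda_2$. With $\bar h_i$ the image of $h_i$ in $Q$, put
$$\theta(h_1)=\bar h_1\lambda_1,\qquad\theta(h_2)=\bar h_2\lambda_2,\qquad\theta(h_3)=h_3.$$
If $y=ur$ with $\ell(u)<n_2$ and $r\in R$, then $\theta(h)y=hur$ for all $h\in B$, as required.

The kernel of $\langle h_1,h_2\rangle\to Q$ is sent by $\theta$ onto a finite index subgroup of the infinite simple group $[V_U,V_U]$. So $\theta(H)$ contains $[V_U,V_U]$. By \eqref{nbhd}, we have $h_3^k(Y\setminus U)\subset U$ for large $k$. Then $U$ and $U'=h_3^kU$ cover $Y$, and both contain $\eta^+$. As $\theta(H)$ also contains $[V_{U'},V_{U'}]$, Lemma \ref{frag} completes the proof.
\end{proof}

\subsection{Conclusion}\label{concl}

To meet the standing assumptions, we need two known results. The first is due to Olshanskii \cite{Ols93}; for the statement on finite normal subgroups, see Minasyan \cite[Theorem 1]{Min05}.

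\begin{theorem}\label{ols}
Let $G$ be a hyperbolic group and $E\subset G$ a finite subset. Let $G_1,\dots,G_k$ $(k\ge1)$ be non-elementary subgroups, none of which normalizes a non-trivial finite subgroup of $G$. Then $G$ has a non-elementary hyperbolic quotient, with no non-trivial finite normal subgroup, into which $E$ injects and onto which each $G_i$ surjects.
\end{theorem}

The second is a special case of \cite[Theorem 6.14]{DGO17}, since a torsion-free hyperbolically embedded subgroup of a hyperbolic group is malnormal and quasiconvex.

\begin{theorem}\label{dgo}
A non-elementary hyperbolic group with no non-trivial finite normal subgroup has a malnormal quasiconvex free subgroup of rank three.
\end{theorem}

\begin{theorem}\label{main}
Let $G$ be a non-elementary hyperbolic group with no non-trivial finite normal subgroup, and let $E\subset G$ be finite. There are a shift $Y$ as in Section \ref{full}, a finitely presented full group $T\ge V$ of rational homeomorphisms of $Y$, and a surjective homomorphism $G\to[T,T]$ that is injective on $E$. The group $[T,T]$ is infinite, simple and finitely presented.
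\end{theorem}
\begin{proof}
The subgroup $[G,G]$ is non-elementary, so there is a largest finite subgroup of $G$ normalized by it \cite{Ols93}. This finite subgroup is normal in $G$, hence trivial. Applying Theorem \ref{ols} with $G_1=[G,G]$, we may assume that $G$ is perfect.

Let $H$ be given by Theorem \ref{dgo}. It is not all of $G$, since $G$ is perfect. Construct $Y$ as in Section \ref{space}. Choose $L$ as in Paragraph \ref{ext}, and so large that $|g^{-1}g'|\le L$ for all $g,g'\in E$. Let $\theta$ be given by Lemma \ref{theta}, and let $\rho$ be its extension from Theorem \ref{extension}. By part (ii) of that theorem, $\rho$ is injective on $E$.

Let $T$ be the group of homeomorphisms that agree locally with elements of $\rho(G)$. The group $\rho(G)$ contains $[V,V]$, and its generators $\rho(a)$ are similarities on the non-empty open set $Z_{n_0+C}$. By Proposition \ref{contains}, we have $V\le T$ and $[T,T]\le\rho(G)\le T$. Since $G$ is perfect, $\rho(G)=[T,T]$.

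By Proposition \ref{contr2}, Lemma \ref{crit} applies with $\Phi=\rho(F)$. So $T$ consists of rational homeomorphisms and is finitely presented. Its derived subgroup is finitely generated, being a quotient of $G$, and hence finitely presented by Proposition \ref{derivedfp}. It is simple by Lemma \ref{simple}, and infinite because it contains $[V,V]$.
\end{proof}

As $V$ acts minimally on $Y$, this proves Theorems \ref{thA} and \ref{thD}.

\begin{proof}[Proof of Corollary \ref{corB}]
An elementary hyperbolic group is residually finite, hence a limit of finite groups. In the non-elementary case, fix a marking and apply Theorem \ref{thA} to balls of increasing radius. The resulting marked quotients converge to $G$. They are isolated, because they are finitely presented and simple.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Divide each group by its largest finite normal subgroup. In the free product of the resulting groups, no factor normalizes a non-trivial finite subgroup. Theorem \ref{ols} gives a common non-elementary hyperbolic quotient of the factors, to which Theorem \ref{thA} applies.
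\end{proof}

\subsection{Example: Kazhdan groups}\label{kazh}

Let $G$ be a torsion-free cocompact lattice in $\mathrm{Sp}(n,1)$, with $n\ge2$. It is hyperbolic and has Property (T). Property (T) passes to quotients, so it holds for the group $[T,T]$ of Theorem \ref{main}. This proves Corollary \ref{corE}.

It is instructive to compare this with the free product $G=H*\langle s\rangle$, with $s$ of infinite order and $S=\{s^{\pm1}\}$. There $Y$ is the usual boundary of a free group, the deformed action is given by $\rho|_H=\theta$ and $\rho(s)=s$, and $T=V$. For a Kazhdan group this cannot happen, because $V$ has the Haagerup property \cite{Mat15}. The generators are still similarities outside the nowhere dense closed set $Y'$, so the difference between the two cases lies entirely in their germs on $Y'$.

\end{document}
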